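\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}

\begin{document}
\title{Special K\"ahler geometry and the moduli of singular curves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Curves in a holomorphic symplectic surface are Lagrangian, and so the space of their deformations carries a Special K\"ahler structure. Hitchin's idea in \cite{Hit}, developed there for spectral curves in a cotangent bundle, is that this survives when the curves are singular, provided that the periods are taken on the normalization. Here we use that idea on a compact surface to determine how the singular curves on a K3 surface vary in moduli.

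Let $S$ be a complex projective K3 surface and $V$ an irreducible component of the Severi variety of integral curves of geometric genus $g$ on $S$. We allow any homology class and any singularities. Then $\dim V=g$, normalization defines a rational map $\mu:V\dashrightarrow M_g$, and the problem is to decide whether $\mu$ is generically finite.

For smooth curves $V$ is a linear system, and the question is treated by Dutta and Huybrechts \cite{DH} and by the work of van Geemen and Voisin \cite{GV} and Bakker \cite{Ba} on Matsushita's conjecture. For singular curves the known results produce particular components. Some are found by degeneration on a general K3 surface \cite{CFGK}, \cite{Ke}, and Chen and Gounelas \cite{CG1} construct infinitely many with maximal variation in each positive genus on every K3 surface. For an arbitrary component the question was, to our knowledge, open even when $S$ is very general. There it would follow from the conjecture, going back to Schoen \cite{Sch} and still open \cite{CG2}, that $S$ is not dominated by a product of curves.

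We answer it in Theorem \ref{main} for every $S$, every component and every $g\ge 3$:
$$\dim\mu(V)=\begin{cases} g-2&\text{if the curves come from an abelian surface $A\dashrightarrow S$,}\\ g&\text{otherwise.}\end{cases}$$
The first case requires Picard number at least $17$. We also determine the monodromy on the first cohomology of the normalizations, if $g\ge5$ and the general curve is neither trigonal nor a plane quintic (Theorem \ref{mono}). In particular, on a K3 surface of Picard number one every component has maximal variation for all $g\ge1$, and has Zariski dense monodromy in $Sp(2g)$ for all $g\ge 8$.

The proofs of Matsushita's conjecture rest on the irreducibility of the monodromy. Here that is not known beforehand, and in the first case above it is false. We use instead the fact that a 2-form pulled back from a surface has square zero. This converts a flat factor of the Special K\"ahler metric into vector fields on a covering of $S$, and irreducibility is deduced afterwards.

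The last section deals with low genus and examples, and says what is left open.

\section{Severi varieties as integrable systems}

\subsection{Normalization and periods}\label{norm}
From now on $S$ is a projective K3 or abelian surface with holomorphic symplectic form $\sigma$. We let $V$ be an irreducible component of the space of integral curves of geometric genus $g\ge2$ in $S$; on an abelian surface the linear system is not fixed. The one fact we quote about $V$ is that its dimension is $g$ \cite[\S4]{DS}.

Our questions concern the general point, so we replace $V$ by a Zariski open subset or a finite \'etale cover whenever it is convenient. We may then assume that $V$ is smooth and that the normalizations form a smooth projective family $\pi:\cC\rightarrow V$, with fibres $C_b$ and a morphism $f:\cC\rightarrow S$. The 2-form $\Omega=f^*\sigma$ satisfies
\begin{equation}
d\Omega=0,\qquad \Omega\wedge\Omega=0. \label{two}
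\end{equation}

Lift $v\in T_bV$ locally to a vector field $\tilde v$ along $C_b$. Since $\Omega$ restricts to zero on a curve, $\omega_v=i_{\tilde v}\Omega\vert_{C_b}$ is independent of the lift and is a holomorphic 1-form on $C_b$. It vanishes only if the image curve is stationary to first order in the direction $v$, so $v\mapsto\omega_v$ is injective for general $b$. This shows that no family of curves of geometric genus $g$ has dimension greater than $g$. In our case it gives an isomorphism
\begin{equation}
T_bV\cong H^0(C_b,K), \label{iso}
\end{equation}
where $K$ is the canonical bundle, and we shall identify the two spaces.

If $z$ is a local fibre coordinate at $p\in C_b$, write $\omega_v(p)=\xi_p(v)\,dz$. The covectors $\xi_p\in T^*_bV$ trace out the canonical curve, so they are non-zero and span $T_b^*V$. At $p$ we have
\begin{equation}
\Omega=\xi_p\wedge dz\quad\text{modulo }\pi^*\Lambda^2T_b^*V. \label{local}
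\end{equation}
Thus $\Omega$ is nowhere zero and $f$ is a submersion. The space $\ker df=\ker\Omega$ projects isomorphically onto the hyperplane $\ker\xi_p\subset T_bV$.

\subsection{The cubic form}
Let $\cH$ be the bundle on $V$ with fibres $H^1(C_b,\C)$, with its Gauss-Manin connection $\nabla$ and intersection form $\langle\,,\rangle$. If $\alpha$ is a 1-form on the total space which is closed on the fibres, then
\begin{equation}
\nabla_u[\alpha]=[\,i_{\tilde u}d\alpha\vert_{C_b}]. \label{GM}
\end{equation}
Over a ball in $V$ the form $\Omega$ is exact, because its class vanishes on a fibre. Write $\Omega=d\theta$ there. The periods of $\theta$ define a local section $a$ of $\cH$, and (\ref{GM}) says that $\nabla_va=[\omega_v]$. These periods are the special coordinates of \cite{Hit}, and the Special K\"ahler metric is the $L^2$ norm of $\omega_v$.

It follows that $\nabla_u\omega_v-\nabla_v\omega_u=\omega_{[u,v]}$ for holomorphic vector fields $u,v$. As $\cH^{1,0}$ is isotropic, the tensor
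$$c(u,v,w)=\langle\nabla_u\omega_v,\omega_w\rangle$$
is totally symmetric. This is the cubic of Donagi and Markman \cite{DM}. The quadratic form $c(u,\cdot,\cdot)$ is the derivative of the period matrix in the direction $u$. Up to a constant factor, $c(u,v,w)$ is the value on $\omega_v\omega_w$ of the Kodaira-Spencer class
$$\kappa(u)\in H^1(C_b,K^{-1})=H^0(C_b,K^2)^*.$$

\subsection{The space of leaves}\label{leaves}
The fibres of $f$ are the leaves of the null foliation of $\Omega$, which is the point of view of Hurtubise \cite{Hu}. They may be disconnected, so we need to know what their space of components looks like.

Let $S'$ be the normalization of $S$ in the algebraic closure of $\C(S)$ in $\C(\cC)$. Then $f$ factors through a morphism $f':\cC\rightarrow S'$ with connected general fibre. A two-dimensional slice transverse to the fibre of $f$ at $p$ gives a local section of the finite map $S'\rightarrow S$ through $f'(p)$. Since $S'$ is normal, that map is \'etale at $f'(p)$. Hence $U=f'(\cC)$ is open and smooth, $U\rightarrow S$ is \'etale, and $f'$ is a submersion.

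Take a resolution $\tilde S$ of $S'$ which contains $U$. The pull-back of $\sigma$ has no zeros on $U$, and $U$ contains the complete curves $f'(C_b)$. Their class $L$ therefore satisfies
$$L\cdot K_{\tilde S}=0,\qquad L^2\ge 2g-2>0.$$
Now $L$ is nef and big and $K_{\tilde S}$ is effective, so by the Hodge index theorem the minimal model of $\tilde S$ has trivial canonical bundle. The curves contracted on the way lie in the zero set of $\sigma$, and so miss $U$.

On the minimal model, a curve misses $U$ if and only if it is orthogonal to $L$. Such curves form ADE configurations of $(-2)$-curves. Contracting them gives:

\begin{prp}\label{stein}
There is a projective surface $\bar S$, with at worst rational double points and with minimal resolution a K3 or abelian surface, such that $f$ factors as
$$\cC\stackrel{f'}\longrightarrow U\longrightarrow S.$$
Here $U\subset\bar S$ is smooth and has finite complement, $U\rightarrow S$ is \'etale, and $f'$ is a surjective submersion with connected general fibre.
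\end{prp}

We always apply this after all the necessary changes of $V$ have been made. We use it through the following {\it descent principle}. Suppose that each $p\in\cC$ determines a germ at $f'(p)$ of some holomorphic object on $U$, and that the germs for nearby points $p$ are analytic continuations of each other. Then the germ depends only on $f'(p)$. This holds on the general fibre by connectedness. It then holds on every fibre, because $f'$ is open and germs can be compared at a nearby general point.

\section{Isotrivial directions}

\subsection{The kernel of the cubic}\label{kernel}
Let $N\subset TV$ be the kernel of $u\mapsto c(u,\cdot,\cdot)$. We may assume that it has constant rank $k$, and we write $\cN\subset\cH^{1,0}$ for its image under (\ref{iso}). It is tangent to the fibres of the period map, which by the Torelli theorem are the fibres of $\mu$. So
$$\dim\mu(V)=g-k.$$
This subsection adapts the method of \cite{GV} and \cite{Ba}.

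By the symmetry of $c$ there are two descriptions of the kernel. A vector $u$ lies in $N$ if and only if $\nabla_u$ preserves $\cH^{1,0}$. A section $\omega$ of $\cH^{1,0}$ lies in $\cN$ if and only if $\nabla_w\omega\in\cH^{1,0}$ for all $w$. Take sections $u$ of $N$ and $\omega$ of $\cN$, and any holomorphic vector field $w$. Then $\nabla_u\omega$ lies in $\cH^{1,0}$, and so does
$$\nabla_w\nabla_u\omega=\nabla_u\nabla_w\omega+\nabla_{[w,u]}\omega.$$
Hence $\nabla_u\omega\in\cN$. In other words, $\cN$ is parallel along the fibres of $\mu$.

Add a level structure, take a Stein factorization and shrink $V$. We then have a smooth, topologically locally trivial morphism $V\rightarrow Z$ whose fibres are connected and tangent to $N$, and $\cC$ is pulled back from a family over $Z$. Over a fibre $F$ the family is a product $C\times F$, and $\cN$ is a constant subspace of $H^0(C,K)$. If $\omega_1,\dots,\omega_k$ is a basis of this subspace, then
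$$\Omega\vert_{C\times F}=\sum_{j=1}^k\eta_j\wedge\omega_j+\beta.$$
Here $\beta$ is a 2-form on $F$ and, by (\ref{iso}), the $\eta_j$ are pointwise independent 1-forms on $F$.

Now we use the compactness of $S$. If $\bar F$ is a smooth compactification, then $\Omega$ is the pull-back of $\sigma$ by a rational map from $C\times\bar F$, and so extends holomorphically. The $\eta_j$ are therefore holomorphic on $\bar F$, and their classes in $H^1(F,\C)$ are linearly independent. So the K\"unneth component of $[\Omega]$ in $H^1(F,\C)\otimes H^1(C,\C)$ is a linear map
$$H_1(F,\C)\rightarrow H^1(C,\C)$$
whose image is exactly $\cN$. But $[\Omega]$ is a global class on $\cC$, so these maps form a morphism of local systems on $Z$, and the image is a local subsystem. The flat Hermitian form $i\langle\omega,\bar\omega\rangle$ is positive on it, and we obtain:

\begin{prp}\label{flat}
The subbundle $\cN\subset\cH^{1,0}$ is preserved by $\nabla$ and has unitary monodromy.
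\end{prp}

\subsection{From flat sections to vector fields}\label{fields}
Let $v$ be a local section of $N$ such that $\omega_v$ is flat. It is tangent to the fibres of $V\rightarrow Z$, so it has a canonical holomorphic lift $\tilde v$ to $\cC$. Put
$$\alpha=i_{\tilde v}\Omega,\qquad\text{so that}\qquad d\alpha={\mathcal L}_{\tilde v}\Omega.$$
This is a holomorphic 1-form which restricts to $\omega_v$ on each fibre. We claim that it is closed if $g\ge3$.

For any $u\in T_bV$, the form $i_{\tilde u}d\alpha\vert_{C_b}$ is holomorphic. By (\ref{GM}) it represents $\nabla_u\omega_v=0$, and so it vanishes. Thus $d\alpha$ is a holomorphic section of $\pi^*\Lambda^2T^*V$. The fibres being compact, $d\alpha=\pi^*\gamma$ for a 2-form $\gamma$ on the base.

The Lie derivative of the second equation in (\ref{two}) now gives $\Omega\wedge\pi^*\gamma=0$. By (\ref{local}), the part of this equation which involves $dz$ is
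\begin{equation}
\xi_p\wedge\gamma=0\qquad\text{for all }p\in C_b. \label{wedge}
\end{equation}
The $\xi_p$ span $T^*_bV$. In dimension $g\ge 3$, a 2-form whose product with every covector vanishes is zero. So $\gamma=0$, which proves the claim.

The closed form $\alpha$ annihilates $\ker\Omega=\ker df'$. It is therefore locally the pull-back of a holomorphic 1-form on $U$, which we write as $i_Y\sigma$. The vector field $Y$ determines $\omega_v$. In this way each $p\in\cC$ gives a $k$-dimensional Hermitian vector space of germs of vector fields at $f'(p)$, and the descent principle yields:

\begin{prp}\label{vector}
If $g\ge3$, there is a unitary local system ${\mathcal A}$ of holomorphic vector fields on $U$ with $f'^*{\mathcal A}\cong\pi^*\cN$ as local systems.
\end{prp}

\subsection{The abelian surface}
Suppose that $g\ge3$ and $k>0$. The orbifold $\bar S$ has trivial canonical bundle, so by the orbifold version of Yau's theorem it carries a Ricci-flat K\"ahler metric \cite{KT}. Around each point of $\bar S\setminus U$ the punctured uniformizing ball is simply connected. The vector fields in ${\mathcal A}$ are single-valued there and extend by Hartogs' theorem.

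If $Y_1,\dots,Y_k$ is a local orthonormal basis of ${\mathcal A}$, then $\sum\vert Y_j\vert^2$ is a globally defined smooth function on the orbifold. By Bochner's formula its Laplacian is a positive multiple of $\sum\vert\nabla Y_j\vert^2$, where for the moment $\nabla$ is the Levi-Civita connection. Integrating over $\bar S$ shows that the $Y_j$ are parallel. In particular $k\le2$.

The holonomy lies in $SU(2)$, and only the identity element of $SU(2)$ fixes a non-zero vector. So the metric is flat, and by Bieberbach's theorem
$$\bar S=A/G,$$
where $A$ is a complex torus and the finite group $G$ embeds in $SU(2)$ by its linear part. The torus is finite over $\bar S$, hence projective. The map $A\rightarrow\bar S$ is unramified over $U$, and its monodromy there is the holonomy of the metric.

By Proposition \ref{vector}, the local system ${\mathcal A}$ is trivial along $C_b$. The holonomy around any loop in $C_b$ therefore fixes a non-zero vector, and so is trivial. It follows that $C_b\rightarrow U$ lifts to $A$. The general curve of $V$ is thus the birational image of a curve in $A$ under the dominant rational map $A\rightarrow\bar S\dashrightarrow S$.

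Conversely, suppose that the general curve arises in this way from some $A\dashrightarrow S$. The lifts form a $g$-dimensional family in $A$. By the dimension bound of Section \ref{norm}, the closure of this family is invariant under translation. A curve of genus at least two has finite stabilizer in $A$, so $k\ge2$, and then $k=2$ by what we have just proved. Hence:

\begin{thm}\label{main}
Let $S$ be a complex projective K3 or abelian surface, and $V$ an irreducible component of the space of integral curves of geometric genus $g\ge3$ in $S$. Exactly one of the following holds.
\begin{enumerate}
\item[{\rm (i)}] The moduli map $\mu:V\dashrightarrow M_g$ is generically finite.
\item[{\rm (ii)}] There are an abelian surface $A$ and a dominant rational map $A\dashrightarrow S$ such that the general curve of $V$ is the birational image of a curve in $A$. In this case $\dim\mu(V)=g-2$, and the components of the general fibre of $\mu$ consist of the images of translates.
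\end{enumerate}
\end{thm}

In case (ii) the transcendental cohomology of $S$ embeds in that of $A$, and so has rank at most $5$. Thus (i) always holds on a K3 surface of Picard number at most $16$. On an abelian surface we are always in case (ii), and the content of the theorem is that translations are the only source of isotriviality.

\begin{rmk}
The Kodaira-Spencer map is the connecting homomorphism of the normal sequence $0\rightarrow K^{-1}\rightarrow f^*TS\rightarrow K\rightarrow0$ on $C_b$. So (i) is equivalent to $H^0(C_b,f^*TS)=0$ for general $b$.
\end{rmk}

\section{Monodromy}
Let $\cH'\subset\cH$ be the orthogonal complement of $\cN\oplus\bar\cN$. It is a real variation of Hodge structure, equal to $\cH$ in case (i) and of rank $2g-4$ in case (ii). The cubic is nondegenerate on $\cH'^{1,0}$, in the sense that $u\mapsto c(u,\cdot,\cdot)$ is injective there.

In Sections \ref{split} and \ref{symp} we assume that $g\ge5$ and that the general curve $C=C_b$ is neither trigonal nor a plane quintic. By Petri's theorem \cite{ACGH}, the ideal of its canonical image is then generated by quadrics. This includes the hyperelliptic case, where the image is a rational normal curve.

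\subsection{Splittings of the cubic}\label{split}
Suppose that $\cH'$ has a non-zero proper real subvariation $\cH_1$. We may take it to have at most half the rank of $\cH'$. Let $\cH_2$ be its orthogonal complement in $\cH$, and put $W_i=\cH_i^{1,0}$ and $g_i=\dim W_i$. Then
$$g_1+g_2=g,\qquad 1\le g_1\le g_2,\qquad g_2\ge3.$$
The connection preserves the splitting, so $c(u,v,w)=0$ for $v\in W_1$ and $w\in W_2$. By symmetry $c=c_1+c_2$, where $c_i$ factors through the projection onto $W_i$.

Write $R_m$ for the image of $S^mH^0(C,K)$ in $H^0(C,K^m)$. Every partial derivative of $c_1$ has the form $c(u,\cdot,\cdot)$ with $u\in W_1$. It is therefore given by a Kodaira-Spencer class, and annihilates the quadrics containing the canonical image. These quadrics generate the ideal, so $c_1$ is a linear form on $R_3$. It vanishes on $W_2\cdot R_2$.

Let $B$ be the base divisor of the linear system $W_2$. We claim that
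\begin{equation}
W_2\cdot R_2=R_3\cap H^0(C,K^3(-B)). \label{green}
\end{equation}
Green's $H^0$-lemma \cite[Theorem 4.e.1]{Gr} states that if $W\subset H^0(P)$ is base point free and $h^1(QP^{-1})\le\dim W-2$, then $W\otimes H^0(Q)\rightarrow H^0(PQ)$ is surjective. If $C$ is not hyperelliptic, then $R_m=H^0(C,K^m)$ by Noether's theorem. We take $P=K(-B)$ and $Q=K^2$, and the condition holds because $h^1(K(B))\le1\le g_2-2$. If $C$ is hyperelliptic, then $R_m=H^0(\PP^1,\cO(m(g-1)))$ and $B$ is pulled back from $\PP^1$. The same lemma applies on $\PP^1$, where the relevant $h^1$ is zero.

Equation (\ref{green}) has two consequences. First, a form in $W_1$ which vanishes on $B$ lies in the kernel of $c_1$, and so is zero. Hence
\begin{equation}
\deg B\ge g_1. \label{degB}
\end{equation}
Second, for $u\in W_1$ the class $\kappa(u)$ annihilates $R_2\cap H^0(C,K^2(-B))$. In fact it annihilates all of $H^0(C,K^2(-B))$. This needs comment only in the hyperelliptic case, where $R_2$ is the invariant part of $H^0(C,K^2)$ and $\kappa(u)$, being invariant, kills the anti-invariant part. So $\kappa(u)$ maps to zero in $H^1(C,K^{-1}(B))$.

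Such a class leads to a fixed quotient curve, by the local Castelnuovo-de Franchis argument of Gonz\'alez-Alonso, Stoppino and Torelli \cite{GST}. We give the details. Take a small disc $\Delta\subset V$ which is an integral curve of a nowhere zero vector field $u$ in $W_1$, and over which the divisors $B$ form a flat family. Let $X\rightarrow\Delta$ be the family of curves over it. The extension
$$0\rightarrow\cO_X\rightarrow\Omega^1_X\rightarrow K\rightarrow0$$
has class $\kappa(u)$ on each fibre, so it splits over $K(-B)$ on each fibre. As $H^0(C,K^{-1}(B))=0$, these splittings are unique and fit together to give an inclusion $K(-B)\subset\Omega^1_X$.

Since $c(u,W_2,\cdot)=0$, the bundle $W_2$ is flat along $\Delta$. A flat basis lifts through the inclusion to holomorphic 1-forms $\alpha_1,\dots,\alpha_{g_2}$ on $X$. They are pointwise proportional, and they are closed by (\ref{GM}). Put $\phi_j=\alpha_j/\alpha_1$. Then $d\phi_j\wedge\alpha_1=0$, so $\alpha_1=h\,d\phi_2$ for a meromorphic function $h$, and $dh\wedge\alpha_1=0$ as well.

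The meromorphic map $(h,\phi_2,\dots,\phi_{g_2})$ on $X$ thus has rank one, and it is non-constant on the fibres. So the general fibres all map onto the same compact curve, whose normalization we call $D$. The forms $\alpha_j=\phi_jh\,d\phi_2$ are pulled back from $D$. They are holomorphic there because their pull-backs are, and therefore $g(D)\ge g_2$.

The covering $C\rightarrow D$ is ramified, since otherwise the family over $\Delta$ would be locally trivial, whereas $\kappa(u)\ne0$. If $d\ge2$ is its degree and $r>0$ the degree of its ramification divisor, then $r$ is even and the Riemann-Hurwitz formula gives
$$4g_2-2\ \ge\ 2g-2\ =\ d(2g(D)-2)+r\ \ge\ 4g_2-4+r.$$
This forces $r=d=2$ and $g(D)=g_2=g_1$. Then $W_2$ is the pull-back of $H^0(D,K)$ and $B$ is the ramification divisor. So $\deg B=2<g_1$, which contradicts (\ref{degB}). We have proved:

\begin{prp}\label{simple}
The variation $\cH'$ has no non-zero proper real subvariation, and this remains true on any finite cover of $V$.
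\end{prp}

\subsection{The symplectic group}\label{symp}
Pass to a finite cover on which the Zariski closure of the monodromy group of $\cH'$ is connected, and let ${\mathfrak g}$ be its complex Lie algebra. By Deligne \cite[1.12, 1.13]{De}, the local system $\cH'$ is semisimple and is a direct sum of complex subvariations, each irreducible as a local system. Let $\varpi$ be the projection onto one of them which is orthogonal for the form $i\langle x,\bar y\rangle$. It is flat, it preserves Hodge types, and its adjoint for $\langle\,,\rangle$ is $\bar\varpi$.

The definition of the cubic gives $c(u,\varpi v,w)=c(u,v,\bar\varpi w)$, and likewise with $\varpi$ and $\bar\varpi$ exchanged. Using the symmetry of $c$ to move the operator around all three arguments, we find
$$c(\varpi u,v,w)=c(u,\bar\varpi v,w)=c(u,v,\varpi w)=c(\bar\varpi u,v,w).$$
By nondegeneracy $\varpi=\bar\varpi$ on $\cH'^{1,0}$, and by conjugation on all of $\cH'$. The subvariation is therefore real, and by Proposition \ref{simple} it is the whole of $\cH'$. So ${\mathfrak g}$ acts irreducibly on a fibre $H$ of $\cH'$.

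The reductive algebra ${\mathfrak g}\subset{\mathfrak{sp}}(H)=S^2H^*$ is the annihilator of its invariant tensors. By the theorem of the fixed part, the Hodge components of these tensors are flat, and so they are killed by the derivative of the period map. It follows that $c(u,\cdot,\cdot)\in{\mathfrak g}$ for every $u$, where we regard $c$ as a cubic on $H$ through the projection to $H^{1,0}$. This says that $c$ is a non-zero element of the first prolongation of ${\mathfrak g}$.

According to the classification of Cartan, Kobayashi and Nagano \cite{KN}, an irreducible complex linear Lie algebra with non-zero first prolongation either contains the scalars or is ${\mathfrak{sl}}(H)$ or ${\mathfrak{sp}}(H)$. Hence:

\begin{thm}\label{mono}
In the situation of Theorem \ref{main}, suppose that $g\ge5$ and that the normalization of the general curve is neither trigonal nor a plane quintic. Then the monodromy group of $\cH'$ is Zariski dense in the symplectic group. This is $Sp(2g)$ in case {\rm (i)} and $Sp(2g-4)$ in case {\rm (ii)}.
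\end{thm}

For Lagrangian fibrations of compact hyperk\"ahler manifolds the analogous question is studied by Varvak \cite{Va}.

\subsection{Trigonal curves}
The hypothesis on trigonality can be removed when $S$ is a K3 surface of Picard number one and $g\ge8$. Since $\bar S$ dominates $S$, its resolution has transcendental cohomology of rank $21$. So $\bar S$ is a smooth K3 surface of Picard number one, and $U$ is simply connected.

Suppose that the general curve is trigonal. We may assume that the pencils are given by a map $x:\cC\rightarrow\PP^1$, and we put $E=x^*\cO(1)$. The canonical curve $C$ lies on the scroll $\Sigma=\PP(\cO(a_1)\oplus\cO(a_2))$, where $a_1+a_2=g-2$ and $a_i\ge(g-4)/3$ by Maroni's bound. In particular $a_i\ge2$. Its class is $3\ell-(g-4)\rho$, where $\ell$ is the hyperplane class and $\rho$ is a ruling.

The product $H^0(\ell)\otimes H^0(\ell-2\rho)\rightarrow H^0(2\ell-2\rho)$ on $\Sigma$ is surjective because $a_i\ge2$. The restriction of $H^0(2\ell-2\rho)$ to $C$ is surjective because $-\ell+(g-6)\rho$ has no cohomology. Therefore
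\begin{equation}
H^0(C,K)\otimes H^0(C,KE^{-2})\rightarrow H^0(C,K^2E^{-2})\quad\text{is surjective.} \label{mult}
\end{equation}

By Section \ref{norm}, the restriction of $\ker df$ to $C$ is the kernel $M$ of the evaluation map $T_bV\otimes\cO\rightarrow K$. The derivative of $x$ along the fibres of $f$ is a homomorphism $M\rightarrow x^*T\PP^1=E^2$. The obstruction to extending it to $T_bV\otimes\cO$ lies in the kernel of
$$H^1(C,E^2K^{-1})\rightarrow T_b^*V\otimes H^1(C,E^2),$$
which vanishes by (\ref{mult}) and Serre duality. The extension is unique since $H^0(C,E^2K^{-1})=0$. Moreover $H^0(C,E^2)=H^0(\PP^1,T\PP^1)$. So we have a $PGL(2,\C)$-connection on $V\times\PP^1$ for which $(\pi,x)$ maps the fibres of $f$ to horizontal submanifolds.

The curvature at $b$ is a section $\Theta$ of $\Lambda^2T_b^*V\otimes\cO(2)$ over $\PP^1$. Its value at $t=x(p)$ vanishes on $\ker\xi_p$, because $\ker df$ is integrable. As in (\ref{wedge}), this means that $\xi_p\wedge\Theta(t)=0$. The three covectors $\xi_p$ over a general $t$ span a plane $\Pi_t\subset T^*_bV$, which is a ruling of the scroll, and so $\Theta(t)\in\Lambda^2\Pi_t$. These lines form a subbundle $\cO(2-g)$, so $\Theta$ is a section of $\cO(4-g)$ and vanishes.

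Composing $x$ with a local flat trivialization now gives a map to $\PP^1$ which is constant along the fibres of $f'$, and which is well defined up to $PGL(2,\C)$. By the descent principle and the simple connectivity of $U$, it comes from a holomorphic map $U\rightarrow\PP^1$ of degree $3$ on $C_b$. This extends to a pencil on $\bar S$, whose class $e$ satisfies $e\cdot L=3$. As the Picard number is one, $9=e^2L^2\ge2(2g-2)$, which is absurd.

Plane quintics have genus $6$, so Theorem \ref{mono} applies and gives:

\begin{cor}\label{one}
On a K3 surface of Picard number one, every irreducible component of every Severi variety of curves of geometric genus $g\ge8$ has Zariski dense monodromy in $Sp(2g)$. In particular, the Jacobian of the normalization of its very general curve is simple, with endomorphism ring $\Z$.
\end{cor}

\section{Consequences and examples}

\subsection{Genus one and two}
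The assumption $g\ge3$ entered at equation (\ref{wedge}). In lower genus a standard Hodge-theoretic obstruction, of the kind used in \cite{Sch} and \cite{GV}, takes its place for most K3 surfaces.

Suppose that the transcendental Hodge structure $T$ of a K3 surface $S$ has odd rank. Suppose also that a family of curves of geometric genus $g=1$ or $2$ on $S$ has a positive-dimensional fibre over the moduli space. Then there is a dominant rational map $C\times F\dashrightarrow S$, where $F$ is a curve and $C$ has genus $g$. This embeds $T$ in $H^1(C)\otimes H^1(F)$.

By Zarhin's theorem \cite{Za}, the Hodge group of $T$ is the restriction of scalars of a special orthogonal group in $m$ variables from a totally real field of degree $d$. Here $dm={\rm rk}\,T$ and $m\ge3$. Since $m$ is odd, its Lie algebra ${\mathfrak h}$ is simple over $\Q$. It is an ideal in the Lie algebra of the Hodge group of $H^1(C)\oplus H^1(F)$.

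The ${\mathfrak h}$-component of the Hodge grading has three eigenvalues on the irreducible summand of $T\otimes\C$ which contains $\sigma$. That summand therefore cannot occur in the weight one structure $H^1(F)$. So ${\mathfrak h}$ acts non-trivially, hence faithfully, on $H^1(C)$. Comparing ranks with ${\mathfrak{sp}}(4)$ gives $d(m-1)/2\le2$, and as $d$ is odd we get ${\rm rk}\,T\le5$. Together with Theorem \ref{main}, this proves:

\begin{cor}\label{all}
Let $S$ be a projective K3 surface whose Picard number is odd and at most $15$, for example a very general one. Then the moduli map is generically finite on every irreducible component of every Severi variety of curves of positive geometric genus on $S$.
\end{cor}

Some restriction on $S$ is needed in genus one, as isotrivial elliptic fibrations show.

\subsection{Kummer surfaces}
Let $S$ be the Kummer surface of $A$. A smooth curve of genus $g$ in $A$, in general position under translation, maps birationally to $S$. It moves in a $g$-dimensional family, so case (ii) does occur. The constant subvariation $H^1(A)$ gives a flat factor of complex dimension two in the Special K\"ahler metric, and Theorem \ref{main} says that for $g\ge3$ there are no other flat factors. This is a compact counterpart of the flat subsystems in \cite{Hit}, which also come from an unramified covering on which there are holomorphic 1-forms.

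The curves in case (ii) on a K3 surface are always singular. Indeed, the map $A\dashrightarrow S$ has degree at least two, and it is \'etale wherever it is defined because the pull-back of $\sigma$ has no zeros. The preimage of a general curve of $V$ thus has a second component. This meets the ample lift at a point where the map is defined, and such a point gives two branches of the curve in $S$. So for $g\ge3$ Theorem \ref{main} contains the statement about smooth curves from which we started.

\subsection{Isotrivial families}
We have not decided whether Theorem \ref{main} holds for $g=2$ on the K3 surfaces outside Corollary \ref{all}. Nor have we shown that a very general K3 surface is not dominated by a product of curves. What we have shown is that, on such a surface, isotrivial families lie in a proper closed subset of each component of each Severi variety. The argument of Section \ref{kernel} needs the tangent space to fill out all of $H^0(C,K)$, and so does not apply directly to that subset.

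\end{document}
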